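\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\sfr}{\mathfrak{s}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
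\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\title[Local-to-global rigidity of symmetric spaces]{Coarse local-to-global rigidity of \\ symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irreducible symmetric space $X$ of noncompact type and rank at least three can be recognized from its coarse geometry at a single scale. If every ball of radius $CA$ in a geodesic metric space $Y$ is $(\lambda,A)$-quasi-isometric to a ball in $X$, where $C$ depends only on $X$ and $\lambda$, then $Y$ is quasi-isometric to a manifold covered by $X$. The constants $\lambda,A\geq1$ are arbitrary, and $Y$ need not be smooth, compact or homogeneous. As a consequence, an infinite finitely generated group whose Cayley graph contains one such ball is, up to a finite kernel, a uniform lattice in the isometry group of $X$.

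The proof first replaces $Y$ by a Riemannian manifold and then deforms this manifold by Ricci flow. The first step rests on a version of the Kleiner--Leeb rigidity theorem for balls, in which the additive error may be proportional to the radius.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Local-to-global rigidity}
Let $(X,\ov g)$ be an irreducible symmetric space of noncompact type, scaled so that $\Ric=-\frac12\ov g$. Bamler \cite{Bam} proved that, unless $X$ is a real or complex hyperbolic space, normalized Ricci flow undoes every uniformly small perturbation of a metric that is locally isometric to $X$. There the locally symmetric metric is part of the data. In this paper we use the flow to produce such a metric, starting from a metric space that resembles $X$ only locally and only coarsely.

A map $f$ between metric spaces is a \emph{$(\lambda,A)$-quasi-isometric embedding} if
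\[ \lambda^{-1}d(p,q)-A\leq d(f(p),f(q))\leq\lambda\, d(p,q)+A \]
for all $p,q$. It is a \emph{$(\lambda,A)$-quasi-isometry} if, in addition, its image is $A$-dense.

\begin{Definition}
Let $Y$ be a metric space. A \emph{$(\lambda,A)$-chart of radius $R$} at $y\in Y$ is a $(\lambda,A)$-quasi-isometric embedding $f:B(y,R)\to X$ such that every point of $B(f(y),R/2\lambda)$ has distance at most $A$ from the image of $f$.
\end{Definition}

We call $Y$ \emph{simply connected at scale $A$} if the simplicial complex spanned by the finite subsets of $Y$ of diameter at most $A$ is simply connected. Our main result is the following.

\begin{Theorem}\label{Thm:main}
Assume that $X$ has rank at least $3$, and let $1\leq\lambda<\lambda'$. There is a constant $C=C(X,\lambda,\lambda')$ such that the following holds for every $A\geq1$.

Let $Y$ be a geodesic metric space that has a $(\lambda,A)$-chart of radius $CA$ at every point. Then there are a discrete torsion-free subgroup $\Gamma<\Isom(X)$ and a $(\lambda',CA)$-quasi-isometry $Y\to\Gamma\backslash X$. If $Y$ is simply connected at scale $A$, then $\Gamma$ can be taken to be trivial.
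\end{Theorem}

Neither $\lambda-1$ nor $A$ is assumed to be small, and no compatibility between the charts is required. The linear dependence of the radius on $A$ is optimal, since charts of radius $A/2$ always exist. When $A$ is large, the charts carry no information at the curvature scale of $X$. The case $\lambda=1$ gives a pinching theorem in the Gromov--Hausdorff topology at an arbitrarily large scale.

\begin{Corollary}\label{Cor:GH}
Assume that $X$ has rank at least $3$. For every $\lambda'>1$ there is an $\varepsilon>0$ with the following property. Let $Y$ be a geodesic space, and suppose that for some $R\geq1/\varepsilon$ all $R$-balls of $Y$ have pointed Gromov--Hausdorff distance at most $\varepsilon R$ from an $R$-ball of $X$. Then $Y$ is $(\lambda',R)$-quasi-isometric to a complete manifold covered by $X$.
\end{Corollary}

For groups a single ball is enough, and finite presentability need not be assumed.

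\begin{Corollary}\label{Cor:groups}
Assume that $X$ has rank at least $3$. For every $\lambda\geq1$ there is a constant $C=C(X,\lambda)$ with the following property. Let $\Lambda$ be a group with a finite generating set whose Cayley graph has, for some $A\geq1$, a $(\lambda,A)$-chart of radius $CA$ at the identity. Then $\Lambda$ is a quotient of a finitely generated group that is quasi-isometric to $X$. If $\Lambda$ is infinite, then it has a finite normal subgroup whose quotient is a uniform lattice in $\Isom(X)$.
\end{Corollary}

Theorem \ref{Thm:main} is a higher rank counterpart of Gromov's Cartan--Hadamard theorem \cite{Gro}, by which hyperbolicity can be checked on balls whose radius is proportional to the hyperbolicity constant. In rank one, however, the quasi-isometry type is not determined locally. For $n\geq3$ and small $\varepsilon>0$, the Hadamard manifold
\[ dt^2+e^{2t}(dx_1^2+\ldots+dx_{n-2}^2)+e^{2(1+\varepsilon)t}dx_{n-1}^2 \]
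has $(2,1)$-charts into $\IH^n$ of arbitrarily large radius, and it is not quasi-isometric to $\IH^n$ by \cite{Pan}. Closed examples were found by Gromov and Thurston \cite{GT}.

In higher rank, Kleiner and Leeb \cite{KL} and Eskin and Farb \cite{EF} showed that every quasi-isometry of $X$ is at bounded distance from an isometry. This classifies the groups that are \emph{globally} quasi-isometric to $X$, and Corollary \ref{Cor:groups} replaces the global hypothesis by a condition on one ball. Local-to-global results with \emph{exact} local hypotheses go back to Tits \cite{Tits} for buildings; for graphs see Benjamini and Ellis \cite{BE} and de la Salle and Tessera \cite{ST}. Closed manifolds whose curvature is close to that of $X$ were studied by Min-Oo and Ruh \cite{MR}. The plan of deforming an almost Einstein metric of negative curvature by Ricci flow is due to Min-Oo \cite{MO} and Ye \cite{Ye}; see \cite{FO} for its limitations near hyperbolic metrics. We are not aware of an earlier result that determines the quasi-isometry type of a general metric space from coarse local data modelled on $X$.

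We need rank $3$, as opposed to rank $2$, in one place only, namely in Proposition \ref{Prop:vanish}. Our arguments do not answer the following question.

\begin{Question}
Does Corollary \ref{Cor:groups} hold if $X$ has rank $2$?
\end{Question}

\subsection{Quasi-isometries between balls}
The first ingredient in the proof of Theorem \ref{Thm:main} says that any two charts are compatible. It holds in rank $2$ as well.

\begin{Theorem}\label{Thm:charts}
Assume that $X$ has rank at least $2$, and let $\lambda,N\geq1$. The following holds for every sufficiently large $C$ and every $A\geq1$. If $f,f'$ are $(\lambda,A)$-charts of radius $C^2A$ at the same point $y$ of a metric space, then there is a $\gamma\in\Isom(X)$ with
\[ d\big(f(p),\gamma f'(p)\big)\leq CA\qquad\text{for all }p\in B(y,NCA). \]
\end{Theorem}

For bounded $A$ this follows from \cite{KL} by compactness. For unbounded $A$ the limiting object is a map of the asymptotic cone of $X$, and there is a new difficulty. The cone is a Euclidean building over Robinson's field of asymptotic numbers \cite{KSTT}, and automorphisms of this valued field induce maps of the building that do not come from isometries of $X$. We exclude them by an argument in the spirit of Hyers' stability theorem for additive functions \cite{Hy}.

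\subsection{Outline of the paper}
An isometry of $X$ that moves the points of a ball of radius $T$ by much less than $T$ is exponentially close to the identity. Hence the isometries supplied by Theorem \ref{Thm:charts} satisfy the cocycle condition up to a very small error, although the charts themselves are very rough. This allows us to assemble a complete Riemannian manifold that is quasi-isometric to $Y$ and locally smoothly close to $X$. Bamler's $L^1$-estimate for the heat kernel of the Einstein operator then implies that Ricci flow moves this metric only slightly and converges to an Einstein metric. Finally, a vanishing theorem for bounded $2$-forms shows that the limit is locally symmetric.

Sections \ref{sec:analysis} and \ref{sec:geometry} collect the analytical and geometric tools. Theorem \ref{Thm:charts} is proved in Section \ref{sec:charts}, and the manifold is constructed in Section \ref{sec:manifold}. Section \ref{sec:Einstein} deals with Einstein metrics. In Section \ref{sec:proofs} we run the flow and prove Theorem \ref{Thm:main} and its corollaries.

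From now on $X$ has rank at least $2$, and $o\in X$ is a base point. Unless stated otherwise, $c,C>0$ denote constants that depend only on $X$ and may change from line to line.

\section{Analytical preliminaries}\label{sec:analysis}
\subsection{Ricci flow}
For a metric $g$ put $E=\Ric+\frac12g$. We consider the normalized Ricci flow
\begin{equation}\label{eq:RF}
\partial_tg_t=-2E_t .
\end{equation}
Let $\Rm$ act on symmetric bilinear forms in the usual way, so that $\Rm(g)=\Ric$. Along \eqref{eq:RF} we have
\begin{equation}\label{eq:E}
\partial_tE=\triangle E+2\Rm(E)-2E\circ E .
\end{equation}
By Shi's work \cite{Shi}, the flow starting from a complete metric of bounded curvature exists as long as the curvature stays bounded. If $|\Rm|$ is bounded uniformly in time and all derivatives of $\Rm$ are bounded initially, then these derivatives are bounded uniformly in time.

We will also use the interpolation inequality $\|\nabla^kT\|_\infty^2\leq C_k\|T\|_\infty\|\nabla^{2k}T\|_\infty$ for tensors $T$ on complete manifolds. Interior estimates are always applied after pulling back by an exponential map, so they do not involve the injectivity radius.

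\subsection{The Einstein operator}
On $X$ let $L=-\triangle-2\Rm$, and let $\mathcal Bh=\nabla^*h+\frac12\nabla\tr h$, regarded as a vector field. The linearization of the equation $E=0$ at $\ov g$ is
\begin{equation}\label{eq:linE}
Lh=\mathcal L_{\mathcal Bh}\,\ov g .
\end{equation}
Every Lie derivative $\mathcal L_V\ov g$ solves \eqref{eq:linE}, and $\mathcal B(\mathcal L_V\ov g)=(-\triangle+\frac12)V$.

\begin{Theorem}[{\cite[Theorem 4.3, Proposition 5.1 and Section 6.2]{Bam}}]\label{Thm:Bamler}
The heat kernel of $L$ has $L^1$-norm at most $Ce^{-ct}$ at time $t$. Consequently, every bounded solution of $\partial_th=-Lh$ on $X\times[0,T]$ satisfies $\|h_t\|_\infty\leq Ce^{-ct}\|h_0\|_\infty$.
\end{Theorem}

\begin{Lemma}\label{Lem:gauge}
If a solution $h$ of \eqref{eq:linE} is bounded together with each of its derivatives, then $h=\mathcal L_V\ov g$ for some vector field $V$.
\end{Lemma}
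\begin{proof}
The vector field $V=\int_0^\infty e^{-t/2}e^{t\triangle}\mathcal Bh\,dt$ is bounded and solves $(-\triangle+\frac12)V=\mathcal Bh$. By elliptic regularity its derivatives are bounded. So $h'=h-\mathcal L_V\ov g$ is a bounded solution of \eqref{eq:linE} with $\mathcal Bh'=0$. Then $Lh'=0$, and $h'=0$ by Theorem \ref{Thm:Bamler}.
\end{proof}

\subsection{Normal coordinates}
Let $(M,g)$ have the same dimension as $X$, and let $\ov{\Rm}$ be the curvature tensor of $X$ at $o$. Put
\[ \delta_g(p)=\min_u|u^*\Rm_p-\ov{\Rm}|+|\nabla\Rm|(p), \]
where $u$ runs over the linear isometries $T_oX\to T_pM$, and
\[ \delta(g)=\sup_M\delta_g,\qquad\delta_k(g)=\delta(g)+\sum_{j=2}^k\sup_M|\nabla^j\Rm| . \]
By Cartan's theorem, a complete connected manifold with $\delta(g)=0$ is covered by $X$. We need a quantitative form of this. If $M$ is complete and $p\in M$, choose a minimizing $u$ and set $\phi_p=\exp_p\circ\,u\circ\exp_o^{-1}:X\to M$.

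\begin{Lemma}\label{Lem:normal}
If $\delta_{k+1}(g)\leq1$, then $\|\phi_p^*g-\ov g\|_{C^k(B(o,r))}\leq C(k,r)\,\delta_{k+1}(g)$.
\end{Lemma}
\begin{proof}
For $s\in[0,1]$, map $v\in T_oX$ to the frame obtained by parallel transport of $u$ along $t\mapsto\exp_p(tuv)$, $0\leq t\leq s$. Let $\vartheta_s,\kappa_s,R^j_s$ be the pullbacks of the solder form, the connection form and $\nabla^j\Rm$ under this map. Then $\vartheta_0=0$, $\kappa_0=0$ and
\begin{gather*}
\partial_s\vartheta_s=dv+\kappa_sv,\qquad\partial_s\kappa_s=R^0_s(v,\vartheta_s),\qquad\partial_sR^0_s=R^1_s(v),\\
dR^j_s=R^{j+1}_s(\vartheta_s)-\kappa_s\cdot R^j_s .
\end{gather*}
We argue by induction on $k$, on the ball $|v|\leq r$. Suppose that $\vartheta_s,\kappa_s$ are bounded in $C^{k-1}$; for $k=0$ nothing is assumed. The last equation gives $\|R^1_s\|_{C^k}\leq C(k,r)\delta_{k+1}(g)$. The third equation gives the same bound for $R^0_s-\ov{\Rm}$. The first two equations are linear, so the same bound holds for the difference between $(\vartheta_s,\kappa_s)$ and the corresponding forms of $X$. Finally, $(\exp_p\circ\,u)^*g=|\vartheta_1|^2$.
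\end{proof}

\section{The geometry of symmetric spaces}\label{sec:geometry}
\subsection{Notation}
Let $G$ be the identity component of $\Isom(X)$, let $K<G$ be the stabilizer of $o$, and let $\gf=\kf\oplus\pf$ be the Cartan decomposition. Then $T_oX=\pf$, and $\ov g$ is given by the Killing form. Fix a maximal abelian subspace $\af\subset\pf$ and a closed Weyl chamber $\af^+\subset\af$. The restricted root spaces are denoted by $\gf_\beta$, and $\nf$ is the sum of the positive ones.

We identify $\Isom(X)$ with $\Aut(\gf)\subset\End(\gf)$, and $Z\in\gf$ with $\ad Z$. We use the standard $K$-invariant inner product on $\gf$ and the associated operator norm. Then $\|\gamma^{-1}\|=\|\gamma\|$ and
\begin{equation}\label{eq:norm}
e^{c\,d(o,\gamma o)}\leq\|\gamma\|\leq e^{C\,d(o,\gamma o)},\qquad d(x,\gamma x)\leq Ce^{C\,d(o,x)}\|\gamma-1\|
\end{equation}
for all $\gamma\in\Isom(X)$ and $x\in X$.

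\subsection{Isometries with small displacement}
\begin{Lemma}\label{Lem:small}
If $\gamma\in\Isom(X)$ moves every point of $B(o,T)$ by at most $D$, and if $T\geq C(D+1)$, then $\|\gamma-1\|\leq e^{-cT}$.
\end{Lemma}
\begin{proof}
Under conjugation by $G$ we have $\End(\gf)=\End_G(\gf)\oplus V$, where $V$ has no invariant vectors. Since $\gf$ is simple, $\End_G(\gf)$ consists of real scalars, or of complex scalars if $\gf$ is complex. Write $\gamma=\mu+v$ accordingly.

Fix a unit vector $H$ in the interior of $\af^+$. Let $\pi^+$ be the projection of $V$ onto the sum of the eigenspaces of $H$ with positive eigenvalue. Its kernel is invariant under the minimal parabolic subgroup $P^-$ opposite to $\nf$, and $G=P^-K$. So $\{w\in V:\pi^+(Kw)=0\}$ is a subrepresentation on which $H$ has no positive eigenvalue. As $H$ has trace zero there, it acts trivially. By simplicity so does $\gf$, and the subrepresentation is zero. It follows that $\max_{k\in K}\|\pi^+(k\cdot v)\|\geq c\|v\|$.

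By assumption, $\|b^{-1}\gamma b\|\leq e^{CD}$ whenever $d(o,bo)<T$. Taking $b^{-1}=\exp(TH/2)k$, we obtain $\|v\|\leq Ce^{CD-cT}$. Since $\gamma$ preserves the Lie bracket, $|\mu^2-\mu|\leq Ce^{CD}\|v\|$. Since $\|\gamma^{-1}\|\leq e^{CD}$, we have $|\mu|\geq\frac12e^{-CD}$. Thus $|\mu-1|\leq Ce^{CD}\|v\|$, and the lemma follows.
\end{proof}

\subsection{Asymptotic cones}\label{subsec:cone}
Fix a sequence $r_i\to\infty$ and a nonprincipal ultrafilter $\omega$. Let $X_\omega$ be the ultralimit of the pointed spaces $(X,r_i^{-1}d,o)$. Statements about sequences are understood to hold for $\omega$-almost all $i$.

A sequence $(x_i)$ of numbers, vectors or matrices is \emph{moderate} if $|x_i|\leq e^{mr_i}$ for some $m$, and \emph{negligible} if $|x_i|\leq e^{-mr_i}$ for every $m$. We write $x\equiv x'$ if $x-x'$ is negligible. Moderate sequences of isometries act on $X_\omega$. By \eqref{eq:norm} and Lemma \ref{Lem:small}, such a sequence $\gamma$ acts trivially if and only if $\gamma\equiv1$. For a subgroup $G'\subset G$, let $G'_\omega$ be the group of isometries of $X_\omega$ induced by moderate sequences in $G'$. The group $G_\omega$ acts transitively.

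\begin{Theorem}[{\cite[Theorems 5.2.1 and 1.2.2]{KL}}]\label{Thm:KL}
The space $X_\omega$ is a thick irreducible Euclidean building modelled on $\af$, with the Weyl group of $X$, and ultralimits of maximal flats are apartments. Every homeomorphism of $X_\omega$ is a homothety.
\end{Theorem}

So the Tits boundary $\partial X_\omega$ is a thick irreducible spherical building of rank at least $2$, on which homotheties act by automorphisms. An isometry that fixes $\partial X_\omega$ pointwise preserves every apartment. By thickness it preserves every wall, and hence it is the identity.

We recall two facts about such spherical buildings \cite[Sections 7.1 and 7.3]{AB}. The \emph{root group} of a half-apartment $\mathcal H$ consists of the automorphisms that fix every chamber having a panel in $\mathcal H\setminus\partial\mathcal H$.
\begin{enumerate}[(a)]
\item For each panel $\pi\subset\partial\mathcal H$, the root group acts freely on the set of chambers that contain $\pi$ and do not lie in $\mathcal H$.
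\item If these actions are transitive for all half-apartments of one apartment, then the corresponding root groups generate a group that acts transitively on pairs consisting of an apartment and a chamber in it. This group then contains all root groups, and so it is normal in the automorphism group.
\end{enumerate}

\begin{Proposition}\label{Prop:normalize}
Every homeomorphism of $X_\omega$ normalizes $G_\omega$.
\end{Proposition}
\begin{proof}
Let $c_0$ be the chamber at infinity of $\exp(\af^+)o$. We use the same names for the faces of the standard apartments of $\partial X$ and $\partial X_\omega$.

Every ray in $X_\omega$ issuing from $o$ is a limit of rays in $X$. It is therefore the image under $K_\omega$ of a ray $\exp(tH)o$ with $H\in\af^+$, and $H$ is determined by the ray because the Cartan projection is Lipschitz. So every chamber of $\partial X_\omega$ is the limit of a sequence of chambers $k_ic_0$ of $\partial X$. By the Iwasawa decomposition, taking limits of chambers commutes with the action of moderate sequences in $G$.

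Suppose that the limit of $k_ic_0$ contains a panel $\pi\subset c_0$, and choose $H$ in the interior of $\pi$. Then $(k_i)$ fixes the ray in direction $H$, so for every $t>0$
\[ \|\exp(-tr_iH)\,k_i\exp(tr_iH)\|\leq e^{r_i}. \]
Hence the components of $k_i$ that lower the eigenvalue of $H$ are negligible. This means that $k_i$ preserves the parabolic subalgebra of $\pi$ up to a negligible error. The flag manifold of this subalgebra is embedded in a Grassmannian, so $k_i$ is negligibly close to the stabilizer of $\pi$ in $K$. Using the Weyl group we conclude: \emph{if $\pi$ is a panel of the standard apartment, then every chamber of $\partial X_\omega$ containing $\pi$ is a limit of chambers of $\partial X$ containing $\pi$.}

Now let $\beta$ be an indivisible root, and put $\mathcal H=\{\beta\geq0\}$ and $U_\beta=\exp(\gf_\beta+\gf_{2\beta})$. If $\pi$ is a panel in $\mathcal H\setminus\partial\mathcal H$, then $U_\beta$ lies in the unipotent radical of the stabilizer of $\pi$, so it fixes all chambers of $\partial X$ containing $\pi$. Thus $(U_\beta)_\omega$ lies in the root group of $\mathcal H$ in $\partial X_\omega$.

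Next let $\pi\subset\partial\mathcal H$, and let $c_+\subset\mathcal H$ and $c_-\not\subset\mathcal H$ be the chambers of the standard apartment containing $\pi$. By the Bruhat decomposition, every chamber $c'\neq c_+$ of $\partial X$ containing $\pi$ equals $uc_-$ for a unique $u\in U_\beta$. The map $c'\mapsto u$ is continuous and semialgebraic. So $\|u\|\leq C\operatorname{dist}(c',c_+)^{-C}$ by the {\L}ojasiewicz inequality, where the distance is taken in the flag manifold. If the limit of $(c'_i)$ differs from $c_+$, then $\operatorname{dist}(c'_i,c_+)$ is not negligible, and $(u_i)$ is moderate. Hence $(U_\beta)_\omega$ is transitive on the set in (a), and it equals the root group.

By (b), every homeomorphism of $X_\omega$ normalizes the group generated by the $(U_\beta)_\omega$. It remains to see that this group is $G_\omega$. The $U_\beta$ generate $G$. By Baire's theorem, every element of $K$ is therefore a product of boundedly many elements from fixed compact subsets of the $U_\beta$. The matrix $\operatorname{diag}(s,s^{-1})\in SL_2(\IR)$ is a product of four elementary matrices of norm at most $C(s+s^{-1})$. So moderate elements of $\exp\af$ are bounded products of moderate elements of the $U_\beta$. Since $G=K\exp(\af)K$, we are done.
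\end{proof}

\section{Rigidity of charts}\label{sec:charts}
\subsection{Introduction}
In this section we prove Theorem \ref{Thm:charts}. Suppose that there are counterexamples $f_i,f_i'$ at points $y_i$, with constants $A_i\geq1$ and $C_i\to\infty$. We may assume that $f_i(y_i)=f_i'(y_i)=o$. Put $r_i=C_iA_i$ and use the notation of Subsection \ref{subsec:cone}.

For $x\in B(o,C_ir_i/2\lambda)$, choose a point $p$ with $d(f'_i(p),x)\leq A_i$ and set $F_i(x)=f_i(p)$. The additive errors $A_i$ are small compared with $r_i$, and the radii $C_ir_i$ are large compared with $r_i$. So the $F_i$ converge to a bi-Lipschitz bijection $F:X_\omega\to X_\omega$.

We will show that $F$ is induced by a moderate sequence of isometries $\gamma_i$. Then $r_i^{-1}d(f_i(p_i),\gamma_if_i'(p_i))\to0$ along $\omega$ for every sequence $p_i\in B(y_i,Nr_i)$, which contradicts the choice of $f_i,f'_i$.

\subsection{An approximate homomorphism}
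For $\gamma,\gamma'\in G$, let $e_i(\gamma,\gamma')$ be the infimum of all $\varepsilon>0$ such that $F_i(\gamma x)$ and $\gamma'F_i(x)$ are defined and have distance at most $\varepsilon r_i$ for all $x\in B(o,r_i/\varepsilon)$. For each $\gamma$ in $\mathcal U=\{\gamma\in G:\|\gamma-1\|\leq1\}$, choose $\varphi_i(\gamma)\in G$ minimizing $e_i(\gamma,\cdot)$ up to an error $1/i$.

Let $\gamma=(\gamma_i)$ be a sequence in $\mathcal U$. By Proposition \ref{Prop:normalize}, $F\gamma F^{-1}$ is induced by some moderate sequence $(\gamma'_i)$ in $G$, and then $e_i(\gamma_i,\gamma_i')\to0$. Hence $e_i(\gamma_i,\varphi_i(\gamma_i))\to0$ as well. So $(\varphi_i(\gamma_i))$ is moderate and induces $F\gamma F^{-1}$.

From now on we omit the index $i$. We have shown that
\[ \varphi(\gamma\gamma')\equiv\varphi(\gamma)\varphi(\gamma')\qquad\text{and}\qquad\varphi(\gamma)\equiv1\iff\gamma\equiv1 \]
for all sequences with $\gamma,\gamma',\gamma\gamma'\in\mathcal U$. Applying this to sequences that nearly maximize the error, we obtain uniform statements. First, there is a negligible $t>0$ with
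\begin{equation}\label{eq:hom}
\|\varphi(\gamma\gamma')-\varphi(\gamma)\varphi(\gamma')\|\leq t^3\qquad\text{whenever }\gamma,\gamma',\gamma\gamma'\in\mathcal U .
\end{equation}
Second, there is a $t_0\in(0,e^{-r}]$ such that $1/t_0$ is moderate and $\|\varphi(\exp Z)-1\|\leq e^{-r}$ for all $|Z|\leq2t_0$. For these $Z$ we define
\[ u(Z)=\log\varphi(\exp Z)\in\gf . \]
In the rest of this section, $O(t^k)$ denotes a quantity that is bounded by $t^k$ times a moderate sequence, uniformly in all variables.

\subsection{Linearization}
\begin{Lemma}\label{Lem:homog}
For $|Z|\leq t_0$ and $|s|\leq1$ we have $u(sZ)=s\,u(Z)+O(t^3)$. In particular, $|u(Z)|\leq|Z|/t_0+O(t^3)$.
\end{Lemma}
\begin{proof}
Let $|s|,|s'|\leq1$. By \eqref{eq:hom}, the elements $\varphi(\exp sZ)$ and $\varphi(\exp s'Z)$ commute up to $O(t^3)$, and so do their logarithms. The Campbell--Hausdorff formula shows that the bounded function $\psi(s)=u(sZ)-s\,u(Z)$ on $[-2,2]$ satisfies
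\[ \psi(s+s')=\psi(s)+\psi(s')+O(t^3),\qquad\psi(1)=0 . \]
Let $m=\sup_{[0,1]}|\psi|$. For $s\in[0,1]$ we have $2\psi(s)=\psi(2s)+O(t^3)$, and if $2s>1$, then $\psi(2s)=\psi(2s-1)+O(t^3)$. Thus $2m\leq m+O(t^3)$. The case $s<0$ follows from $\psi(-s)=-\psi(s)+O(t^3)$.
\end{proof}

\begin{Lemma}\label{Lem:linear}
There is a moderate sequence $\gamma_0$ in $\Aut(\gf)$ with $u(Z)\equiv\gamma_0Z$ for all $|Z|\leq t_0$.
\end{Lemma}
\begin{proof}
Let $(e_j)$ be an orthonormal basis of $\gf$. Define a moderate linear map $\Phi$ by $\Phi e_j=u(t_0e_j)/t_0$. If $Z=\sum Z_je_j$ is bounded, then
\[ \exp(tZ)=\Big(\prod_j\exp(tZ_je_j)\Big)\exp W\qquad\text{with }W=O(t^2). \]
We apply $\varphi$ and use \eqref{eq:hom} and Lemma \ref{Lem:homog}. This gives
\begin{equation}\label{eq:utZ}
u(tZ)=t\,\Phi Z+O(t^2).
\end{equation}
For $|Z|\leq1$, Lemma \ref{Lem:homog} now yields $u(t_0Z)=(t_0/t)\,u(tZ)+O(t^2)=t_0\Phi Z+O(t)$. So $u(Z)\equiv\Phi Z$ for $|Z|\leq t_0$.

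If $\Phi Z$ were negligible for a sequence of unit vectors $Z$, then $\varphi(\exp t_0Z)\equiv1$, although $\exp t_0Z\not\equiv1$. Hence $\Phi$ has a moderate inverse.

For bounded $Z,Z'$, the group commutator of $\exp tZ$ and $\exp tZ'$ has the form $\exp(t^2[Z,Z'])\exp W$ with $W=O(t^3)$. Applying $\varphi$, we find
\[ [u(tZ),u(tZ')]=u(t^2[Z,Z'])+O(t^3)=t\,u(t[Z,Z'])+O(t^3). \]
By \eqref{eq:utZ} this means that $[\Phi Z,\Phi Z']=\Phi[Z,Z']+O(t)$.

So the bracket $\Phi^{-1}[\Phi\,\cdot,\Phi\,\cdot]$ is negligibly close to the bracket of $\gf$, and it lies in the same $GL(\gf)$-orbit. Orbits of real algebraic groups are embedded submanifolds. Therefore this bracket equals $\Psi^{-1}[\Psi\,\cdot,\Psi\,\cdot]$ for some $\Psi\equiv1$. Then $\gamma_0=\Phi\Psi^{-1}$ is an automorphism, and $\gamma_0\equiv\Phi$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{Thm:charts}]
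Put $F'=\gamma_0^{-1}F$. By Lemma \ref{Lem:linear}, $F'$ commutes with $\exp Z$ whenever $|Z|\leq t_0$. Let $\gamma\in G_\omega$ and $\gamma'=F'\gamma F'^{-1}\in G_\omega$. Choose $t_1>0$ such that $1/t_1$ is moderate and such that $Z,\gamma Z,\gamma'Z$ have norm at most $t_0$ for $|Z|\leq t_1$. For these $Z$ we have, as isometries of $X_\omega$,
\[ \exp(\gamma'Z)=\gamma'\exp(Z)\gamma'^{-1}=F'\exp(\gamma Z)F'^{-1}=\exp(\gamma Z). \]
Hence $\gamma'Z\equiv\gamma Z$, and so $\gamma'\equiv\gamma$. Thus $F'$ commutes with $G_\omega$.

The point $o$ is the circumcenter of every $K$-orbit in $X$, so $\max_{k\in K}d(x,kx)\geq d(o,x)$. Therefore $o$ is the only fixed point of $K_\omega$, and $F'(o)=o$. Since $G_\omega$ is transitive, $F'$ is the identity. So $F$ is induced by $\gamma_0$, as required.
\end{proof}

\section{From charts to a Riemannian manifold}\label{sec:manifold}
\subsection{Statement of the result}
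\begin{Proposition}\label{Prop:manifold}
There are constants $B_k$, depending only on $X$ and $k$, with the following property. Given $1\leq\lambda<\lambda'$ and $\eta>0$, there is a $C=C(X,\lambda,\lambda',\eta)$ such that the following holds for all $A\geq1$. Let $Y$ be a geodesic space with a $(\lambda,A)$-chart of radius $CA$ at every point. Then $Y$ is $(\lambda',CA)$-quasi-isometric to a complete Riemannian manifold $(M,g)$ with $\delta_k(g)\leq B_k\eta$ for all $k$. If $Y$ is simply connected at scale $A$, then $M$ is simply connected.
\end{Proposition}

We will embed large balls of $X$ in a Hilbert space and find a submanifold close to all of them. This way of interpolating between almost compatible discs is taken from \cite{FMN}; see also \cite{FIKLN}.

The constants are chosen in the following order. First, $s$ is large depending on $\lambda,\lambda'$, and $S=20\lambda s$. Second, we decrease $\eta$ if necessary. Third, $N$ is large depending on $X,\lambda,S,\eta$. Finally, $a=C_1A$, where $C_1\geq10$ is a constant for which Theorem \ref{Thm:charts} holds with $2N$ in place of $N$. In this section $O(\eta)$ denotes a quantity whose $C^k$-norm is at most $C(X,k)\eta$ for every $k$.

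\subsection{The transition isometries}
Choose a chart $f_y$ with $f_y(y)=o$ at each $y\in Y$. Observe that a chart of radius $R$ at $z$ restricts to a chart of radius $R'$ at $y$ if $4\lambda A<R'\leq R/2$ and $d(y,z)\leq R/8\lambda^2$. So if $C$ is large enough, Theorem \ref{Thm:charts} gives isometries $\gamma_{yz}$, for $d(y,z)\leq Sa$, with
\[ d\big(f_y(p),\gamma_{yz}f_z(p)\big)\leq a\qquad\text{for }p\in B(y,Na). \]
We can arrange that $\gamma_{yy}=1$ and $\gamma_{zy}=\gamma_{yz}^{-1}$. Taking $p=z$ shows that $d(f_y(z),\gamma_{yz}o)\leq a$, and hence
\begin{equation}\label{eq:dist}
\lambda^{-1}d(y,z)-2a\leq d(o,\gamma_{yz}o)\leq\lambda\,d(y,z)+2a .
\end{equation}

Suppose that $w,y,z$ have pairwise distances at most $Sa$. Then $\gamma_{wy}\gamma_{yz}\gamma_{zw}$ moves the points of $f_w(B(w,Na/2))$ by at most $3a$. So it moves all points of $B(o,Na/4\lambda)$ by at most $5a$. By Lemma \ref{Lem:small} and \eqref{eq:norm}, it moves the points of $\ov B(o,2a)$ by at most $C(X)e^{C(X)a-cNa/\lambda}$. We choose $N$ so large that this is less than $\eta$.

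For $\zeta=(w,q)\in Y\times\ov B(o,2a)$ we call $w$ the \emph{index} of $\zeta$, and we put $c_y\zeta=\gamma_{yw}q$ if $d(y,w)\leq Sa$. We have shown that
\begin{equation}\label{eq:cocycle}
d(c_y\zeta,\gamma_{yz}c_z\zeta)\leq\eta
\end{equation}
whenever all terms are defined. Moreover, by \eqref{eq:dist},
\begin{equation}\label{eq:index}
c_y\zeta\in B(o,3sa)\qquad\Longrightarrow\qquad d(y,w)\leq4\lambda sa .
\end{equation}

Fix a small $\sigma=\sigma(X)>0$, and assume $\eta<\sigma/2$. Let $\NN\subset Y\times\ov B(o,2a)$ be a maximal subset such that $d(q,c_w\zeta')\geq\sigma$ for distinct $\zeta=(w,q)$ and $\zeta'$ in $\NN$, whenever $c_w\zeta'$ is defined.

For each $y$, the points $c_y\zeta$, $\zeta\in\NN$, that lie in $B(o,3sa)$ are $\sigma/2$-separated, by \eqref{eq:cocycle} and \eqref{eq:index}. Also, every $x\in B(o,3sa)$ is within $2\sigma$ of some $c_y\zeta$ with $\zeta\in\NN$. Indeed, choose $z$ with $d(f_y(z),x)\leq A$. Then $d(y,z)\leq4\lambda sa$ and $\gamma_{zy}x\in\ov B(o,2a)$. By maximality there is a $\zeta\in\NN$ with $d(\gamma_{zy}x,c_z\zeta)<\sigma$. By \eqref{eq:index} the point $c_y\zeta$ is defined, and \eqref{eq:cocycle} gives the claim.

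\subsection{Embedding in a Hilbert space}
Fix a smooth function $\chi$ with $\chi=1$ on $[0,\frac14]$, $\chi'<0$ on $(\frac14,1)$ and $\chi=0$ on $[1,\infty)$. Define
\[ \Phi_y:B(o,2sa)\to\ell^2(\NN),\qquad\Phi_y(x)_\zeta=\chi\big(d(x,c_y\zeta)\big), \]
where the entry is $0$ if $c_y\zeta$ is undefined. These maps have the following properties.
\begin{enumerate}[(i)]
\item Near any point only boundedly many entries of $\Phi_y$ are nonzero, and one of them equals $1$. All derivatives of $\Phi_y$ are bounded in terms of $X$.
\item $|\Phi_y(x)-\Phi_y(x')|\geq c\min\{1,d(x,x')\}$.
\item If $d(y,z)\leq8\lambda sa$, then $\Phi_y\circ\gamma_{yz}=\Phi_z+O(\eta)$ on the common domain.
\end{enumerate}
Property (i) follows from separation and density, and (iii) follows from \eqref{eq:cocycle} and \eqref{eq:index}. For (ii), extend the geodesic from $x'$ through $x$ by the length $\frac12$, and choose $p=c_y\zeta$ within $2\sigma$ of the endpoint. By convexity of the distance function, $d(x',p)\geq d(x,p)+\frac12d(x,x')$. So the entry $\zeta$ gives the estimate.

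By (i) and (ii) there is a $\tau=\tau(X)\in(0,\frac18)$ such that the image of $B(o,sa+10)$ has a normal tubular neighborhood of radius $2\tau$. On this tube let $\pi_y$ be the map $\Phi_y(x)+\nu\mapsto x$, and let $Q_y(\xi)$ be the orthogonal projection onto the normal space at $\Phi_y(\pi_y\xi)$. Their derivatives are bounded in terms of $X$. Let $U_y$ be the smaller tube of radius $\tau$ over $B(o,sa)$.

Let $\xi\in U_y$. Suppose that either $\xi\in U_z$, or $\xi_\zeta>\frac12$ for some $\zeta\in\NN$ of index $z$. In the first case, $\Phi_y(\pi_y\xi)$ and $\Phi_z(\pi_z\xi)$ have a common nonzero entry. In the second case, $\Phi_y(\pi_y\xi)_\zeta\neq0$. In both cases $d(y,z)\leq8\lambda sa$ and $\gamma_{zy}\pi_y\xi\in B(o,sa+3)$. So (iii) shows that, near $\xi$,
\begin{equation}\label{eq:overlap}
\gamma_{yz}\pi_z=\pi_y+O(\eta),\qquad\Phi_z\pi_z=\Phi_y\pi_y+O(\eta),\qquad Q_z=Q_y+O(\eta).
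\end{equation}

Let $b$ be a smooth function that vanishes on $(-\infty,\frac12]$ and is positive elsewhere. On $U=\bigcup_yU_y$, the functions $\theta_\zeta(\xi)=b(\xi_\zeta)/\sum_{\zeta'}b(\xi_{\zeta'})$ form a partition of unity with bounded multiplicity and bounded derivatives. Writing $z(\zeta)$ for the index of $\zeta$, put
\[ P=\sum_\zeta\theta_\zeta\,\Phi_{z(\zeta)}\pi_{z(\zeta)},\qquad Q=\sum_\zeta\theta_\zeta\,Q_{z(\zeta)} . \]
Let $\Pi(\xi)$ be the spectral projection of $Q(\xi)$ for the part of the spectrum above $\frac12$. By \eqref{eq:overlap} we have $P=\Phi_y\pi_y+O(\eta)$ and $\Pi=Q_y+O(\eta)$ on $U_y$. We define
\[ M=\{\xi\in U:\ \Pi(\xi)(\xi-P\xi)=0\}. \]

On $U_y$, the projection $Q_y$ is injective on the range of $\Pi$. So the defining equation is equivalent to $Q_y\Pi(\xi-P\xi)=0$. For $\xi=\Phi_y(x)+\nu$ this equation reads $\nu=G_y(x,\nu)$ with $G_y=O(\eta)$. By the contraction principle it has a unique solution $\nu_y(x)$, and $\nu_y=O(\eta)$. Hence $M$ is a smooth manifold, and
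\[ \Psi_y=\Phi_y+\nu_y:B(o,sa)\to M\cap U_y \]
is a diffeomorphism with inverse $\pi_y$. We give $M$ the metric $g=\sum_\zeta\theta_\zeta\,\pi_{z(\zeta)}^*\ov g$. By \eqref{eq:overlap},
\begin{equation}\label{eq:metric}
\Psi_y^*g=\ov g+O(\eta).
\end{equation}
This gives $\delta_k(g)\leq B_k\eta$. If $\xi\in M$ and $\theta_\zeta(\xi)\neq0$, then $\xi\in\Psi_{z(\zeta)}(B(o,3a))$. So every point of $M$ is the center of a compact ball of radius $a$, and $M$ is complete.

\subsection{Conclusion}
\begin{proof}[Proof of Proposition \ref{Prop:manifold}]
Define $\Psi:Y\to M$ by $\Psi(y)=\Psi_y(o)$. We have just seen that its image is $4a$-dense. Suppose that $d(y,z)\leq sa/4\lambda$ or $d(\Psi y,\Psi z)\leq sa/4$. Then $\Psi z\in\Psi_y(B(o,sa/2))$. In the first case this follows from \eqref{eq:dist} and (iii), and in the second case from \eqref{eq:metric}. By \eqref{eq:overlap} and \eqref{eq:metric},
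\[ d(\Psi y,\Psi z)=(1+O(\eta))\,d(o,\gamma_{yz}o)+O(\eta). \]
Together with \eqref{eq:dist} this gives, with $\lambda_1=(1+O(\eta))\lambda$,
\begin{equation}\label{eq:localQI}
d(\Psi y,\Psi z)\leq\lambda_1d(y,z)+3a,\qquad d(y,z)\leq\lambda_1d(\Psi y,\Psi z)+3\lambda a .
\end{equation}
Cut a geodesic of $Y$ into pieces of length $sa/4\lambda$ and one shorter piece. The first inequality then shows that $M$ is connected and that
\[ d(\Psi y,\Psi z)\leq(\lambda_1+12\lambda/s)\,d(y,z)+3a\qquad\text{for all }y,z\in Y. \]
Similarly, cut a geodesic of $M$ into pieces of length $sa/5$, and move each division point by at most $4a$ into $\Psi(Y)$. The second inequality gives
\[ d(y,z)\leq(\lambda_1+100\lambda/s)\,d(\Psi y,\Psi z)+20\lambda a\qquad\text{for all }y,z\in Y. \]
For large $s$ and small $\eta$, the map $\Psi$ is therefore a $(\lambda',20a)$-quasi-isometry.

Finally, assume that $Y$ is simply connected at scale $A$. Every loop in $M$ of diameter at most $sa/2$ lies in the image of some $\Psi_y$, so it is contractible. To a closed chain in $Y$ with steps at most $A$, associate the loop in $M$ that joins the images of its points by minimizing geodesics. Every loop in $M$ is homotopic to such a loop. Indeed, subdivide it into pieces of length at most $a$, move the division points into $\Psi(Y)$, and connect the corresponding points of $Y$ along geodesics. The two loops differ by loops of diameter at most $1000\lambda^2a$, which is less than $sa/2$ for large $s$. For the same reason, pushing a chain across a triangle of diameter at most $A$ does not change the homotopy class of the associated loop. So $M$ is simply connected.
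\end{proof}

\section{Einstein metrics that are locally close to $X$}\label{sec:Einstein}
\subsection{Statement of the result}
In this section $X$ has rank at least $3$.

\begin{Proposition}\label{Prop:gap}
There is an $\eta_*>0$ such that every complete metric with $E=0$ and $\delta(g)\leq\eta_*$ satisfies $\delta(g)=0$.
\end{Proposition}

Following Min-Oo and Ruh \cite{MR}, we measure the failure of local symmetry by the curvature of a Cartan connection. This curvature need not be integrable in our situation, so we need a vanishing theorem for bounded forms. It is a version of the vanishing below the rank in \cite[Chapter V]{BW}. Contractions along $\af$ have been used for similar purposes in $L^p$-cohomology; see \cite{BR,LN} and the references given there.

\subsection{Bounded forms with values in $\gf$}
The solvable group $\mathsf S$ with Lie algebra $\sfr=\af\oplus\nf$ acts simply transitively on $X$, and we identify it with $X$. Let $\ov\varpi$ be its Maurer--Cartan form. The operator $\dd=d+[\ov\varpi,\cdot\,]$ on $\gf$-valued forms comes from a flat connection.

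Elements of $\sfr$ act on functions as left invariant vector fields. Let $\FF^\infty$ be the space of smooth functions $f$ such that $Df$ is bounded for every $D$ in the enveloping algebra $U(\sfr)$. Let $\FF^{-\infty}$ be the space of distributions that are finite sums of terms $Df$ with $D\in U(\sfr)$ and $f\in L^\infty$. For either space $\FF$, the operator $\dd$ is the Lie algebra differential on
\[ C^*(\FF)=\FF\otimes\Lambda^*\sfr^*\otimes\gf . \]

\begin{Proposition}\label{Prop:vanish}
$H^2(C^*(\FF^\infty))=0$.
\end{Proposition}
\begin{proof}
\emph{Step 1. If $H\in\af^+$ and $m>0$, then $H+m$ is invertible on $\FF^{-\infty}$.}
Let $(R_tf)(x)=f(x\exp(-tH))$. If $D\in U(\sfr)$ has $\af$-weight $\nu$, then $\nu(H)\geq0$ and $R_t(Df)=e^{-t\nu(H)}DR_tf$. Hence
\[ \int_0^\infty e^{-mt}R_t(Df)\,dt=D\int_0^\infty e^{-(m+\nu(H))t}R_tf\,dt \]
lies in $\FF^{-\infty}$ for $f\in L^\infty$. Since $\frac d{dt}R_t=-HR_t=-R_tH$, the operator $\int_0^\infty e^{-mt}R_t\,dt$ is the inverse of $H+m$.

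\emph{Step 2. For every $\af$-weight $\mu$ of $H^j(\nf,\gf)$ with $j\leq2$, there is an $H\in\af^+$ with $\mu(H)>0$.}
Extend $\af$ to a Cartan subalgebra of $\gf_\IC$ and choose positive roots compatibly with $\nf$. Then $\nf_\IC$ is the nilradical of a parabolic subalgebra, and $\af$ is central in its Levi factor. By Kostant's theorem \cite[Theorem 5.14]{Kos}, the highest weights of the Levi factor on $H^j(\nf_\IC,\gf_\IC)$ have the form $w(\theta+\rho)-\rho$. Here $\theta$ is the highest root of a simple ideal of $\gf_\IC$, $\rho$ is half the sum of the positive roots, and $w$ is a Weyl group element of length $j$.

Such a weight differs from $\theta$ by a combination of at most $j$ simple roots. Each of these restricts on $\af$ to zero or to a simple restricted root. Since the rank is at least $3$, some simple restricted root $\beta$ does not occur among these restrictions. Let $H\in\af^+$ satisfy $\beta(H)=1$ and be annihilated by the other simple restricted roots. Then $\mu(H)=\theta(H)>0$, because the highest root involves all simple roots.

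\emph{Step 3. $H^2(C^*(\FF^{-\infty}))=0$.}
Let $V_\mu$ be the $\af$-weight spaces of $\Lambda^*\nf^*\otimes\gf$, and put $C_\mu=\FF^{-\infty}\otimes\Lambda^*\af^*\otimes V_\mu$. Write $\dd=\dd_0+\dd_1$, where $\dd_1$ consists of the terms in which functions are differentiated along $\nf$. Then $\dd_0$ preserves each $C_\mu$, while $\dd_1$ lowers $\mu$ by positive roots.

The complex $(C_\mu,\dd_0)$ is the tensor product of two complexes. One is the Koszul complex of the commuting operators $H+\mu(H)$, $H\in\af$, on $\FF^{-\infty}$. The other is $V_\mu$, with the differential that computes $H^*(\nf,\gf)$. If the second complex has cohomology in some degree $j\leq2$, then the first is acyclic by Steps 1 and 2. So $H^2(C_\mu,\dd_0)=0$ for all $\mu$.

Order the finitely many weights by their values on a generic element of $\af^+$. The top component of a $\dd$-closed $2$-form is $\dd_0$-closed, and hence $\dd_0$-exact. Subtracting $\dd$ of a primitive removes this component and changes only lower ones. By induction the form is $\dd$-exact.

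\emph{Step 4. Smoothing.}
For $b\in\mathsf S$ let $T_b$ act on $C^*(\FF^{\pm\infty})$ by right translation on functions, and by the coadjoint and adjoint actions on the other two factors. It commutes with $\dd$, and $Z\in\sfr$ acts by $\dd\iota_Z+\iota_Z\dd$. Choose $\chi\in C_c^\infty(\sfr)$ with integral $1$, and put $T=\int\chi(Z)\,T_{\exp Z}\,dZ$. Left invariant derivatives, whether applied before or after $T$, can be moved onto the kernel. So $T$ maps $C^*(\FF^{-\infty})$ to $C^*(\FF^\infty)$.

Let $\psi\in C^2(\FF^\infty)$ be closed. By Step 3, $\psi=\dd\alpha$ for some $\alpha\in C^1(\FF^{-\infty})$. Then
\[ \psi=T\psi-(T\psi-\psi)=\dd\Big(T\alpha-\int\!\!\int_0^1\chi(Z)\,T_{\exp tZ}\,\iota_Z\psi\,dt\,dZ\Big), \]
and the form in parentheses lies in $C^1(\FF^\infty)$.
\end{proof}

\subsection{Cartan connections}
The stabilizer $\hat K\subset O(\pf)$ of $\ov{\Rm}$ is the stabilizer of $o$ in $\Isom(X)$. It has Lie algebra $\kf$ and acts on $\gf$ by orthogonal automorphisms. If $\delta(g)$ is small, then the frames $u$ that minimize $|u^*\Rm-\ov{\Rm}|$ form a smooth principal $\hat K$-bundle $P_g$.

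On $P_g$ let $\varpi_g$ be the $\gf$-valued $1$-form whose $\pf$-component is the solder form, and whose $\kf$-component is the orthogonal projection of the Levi-Civita form to $\kf$. The $\kf$-component is a connection $\nabla^P$ on $P_g$. The curvature
\[ \Omega_g=d\varpi_g+\tfrac12[\varpi_g,\varpi_g] \]
is a section of the bundle associated with $\Lambda^2\pf^*\otimes\gf$. For $\ov g$, the form $\varpi_{\ov g}$ is the Maurer--Cartan form of $\Isom(X)$, so $\Omega_{\ov g}=0$.

The functions $|(\nabla^P)^k\Omega_g|$ are local isometry invariants. Near $\ov g$ they depend in a Lipschitz way on the $(k+4)$-jet of $g$. By Lemma \ref{Lem:normal}, it follows that for complete $g$ with $\delta_{k+5}(g)$ small,
\begin{equation}\label{eq:Omega}
|(\nabla^P)^k\Omega_g|\leq C_k\,\delta_{k+5}(g).
\end{equation}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition \ref{Prop:gap}]
Suppose that there are complete metrics $g_i$ with $E=0$ and $0<\varepsilon_i:=\delta(g_i)\to0$. On an Einstein manifold, $\nabla\Rm$ satisfies a linear equation of the form $\triangle\nabla\Rm=\Rm*\nabla\Rm$. By interior estimates, $\delta_k(g_i)\leq C_k\varepsilon_i$ for all $k$.

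Choose points $p_i$ with $\delta_{g_i}(p_i)\geq\varepsilon_i/2$, and put $g_i'=\phi_{p_i}^*g_i$. By Lemma \ref{Lem:normal}, a subsequence of $(g_i'-\ov g)/\varepsilon_i$ converges smoothly on compact subsets of $X$. The limit $h$ solves \eqref{eq:linE}, but it need not be bounded.

The inclusion $\mathsf S\subset G$ defines a section $e$ of $P_{\ov g}$. On any compact set and for large $i$, let $e_i(x)$ be the frame in $P_{g_i'}$ nearest to $e(x)$, and let $\varpi_i=e_i^*\varpi_{g_i'}$. This form depends smoothly on the $3$-jet of $g_i'$, and it equals $\ov\varpi$ if $g_i'=\ov g$. So $(\varpi_i-\ov\varpi)/\varepsilon_i$ converges locally smoothly to a $\gf$-valued $1$-form $\alpha$. The metric $g_i'$ is the squared norm of the $\pf$-component of $\varpi_i$. Hence $h=h[\alpha]$, where
\[ h[\alpha](v,v)=2\langle\alpha_\pf(v),\ov\varpi_\pf(v)\rangle . \]
Moreover, $e_i^*\Omega_{g_i'}/\varepsilon_i\to\dd\alpha$. By \eqref{eq:Omega}, all covariant derivatives of $\dd\alpha$ are bounded. In the left invariant frame the connection has constant coefficients, so $\dd\alpha\in C^2(\FF^\infty)$.

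By Proposition \ref{Prop:vanish}, $\dd\alpha=\dd\alpha'$ for some $\alpha'\in C^1(\FF^\infty)$. Since $\dd$ is flat and $X$ is simply connected, $\alpha=\alpha'+\dd\xi$ for a smooth function $\xi:X\to\gf$. Let $V$ be the vector field given by $\xi_\pf$ in the frame $e$. The $\pf$-component of $\dd\xi$ is $\nabla V-\ad\xi_\kf$, and the second term is skew. So $h[\dd\xi]=\mathcal L_V\ov g$.

Therefore $h[\alpha']=h-\mathcal L_V\ov g$ solves \eqref{eq:linE} and is bounded with all derivatives. By Lemma \ref{Lem:gauge}, $h=\mathcal L_{V'}\ov g$ for some vector field $V'$. Let $\Theta_s$ be the local flow of $V'$. Near $o$ we have
\[ g_i'=\Theta_{\varepsilon_i}^*\ov g+o(\varepsilon_i)\qquad\text{in }C^3 . \]
The number $\delta_g(o)$ is a Lipschitz function of the $3$-jet of $g$ at $o$, and it vanishes for $g=\Theta_s^*\ov g$. So $\delta_{g_i}(p_i)=o(\varepsilon_i)$, a contradiction.
\end{proof}

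\section{Proofs of the main theorems}\label{sec:proofs}
\subsection{Convergence of the flow}
Let $B_k$ be the constants from Proposition \ref{Prop:manifold}.

\begin{Proposition}\label{Prop:flow}
Let $\eta>0$ be sufficiently small, and let $g_0$ be a complete metric with $\delta_k(g_0)\leq B_k\eta$ for all $k$. Then the flow \eqref{eq:RF} exists for all time and converges smoothly to a complete metric $g_\infty$ with
\[ E_\infty=0,\qquad\delta(g_\infty)\leq C\sqrt\eta,\qquad e^{-C\eta}g_0\leq g_\infty\leq e^{C\eta}g_0 . \]
\end{Proposition}
\begin{proof}
As long as $\delta(g_t)\leq1$, Shi's estimates give bounds $|\nabla^k\Rm|\leq B'_k$ that depend only on $X$ and $k$. On such a time interval, \eqref{eq:E} and the maximum principle give
\begin{equation}\label{eq:growth}
\|E_t\|_\infty\leq e^{C_0(t-t')}\|E_{t'}\|_\infty\qquad\text{for }t'\leq t .
\end{equation}
By Theorem \ref{Thm:Bamler} we can fix $T>1$ such that bounded solutions of $\partial_th=-Lh$ satisfy $\|h_T\|_\infty\leq\frac14e^{-C_0}\|h_1\|_\infty$.

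We claim that there is an $\eta_1\in(0,1)$ with the following property. If a complete flow on $[0,T]$ satisfies $|\nabla^k\Rm|\leq B_k'$ for all $k$ and $\delta(g_t)\leq\eta_1$, then $\|E_T\|_\infty\leq\frac12\|E_0\|_\infty$.

Otherwise there are such flows $g^i_t$ with $\sup_t\delta(g^i_t)\to0$, and points $p_i$ with $|E^i_T|(p_i)>m_i/2$, where $m_i=\|E^i_0\|_\infty$. By \eqref{eq:growth}, $m_i>0$. By interpolation, $\delta_k(g^i_t)\to0$ for every $k$. Pull the flows back by the maps $\phi_{p_i}$ of the metrics $g_0^i$. By Lemma \ref{Lem:normal} and \eqref{eq:RF}, the pulled back flows converge locally smoothly to the constant flow $\ov g$. By \eqref{eq:E}, \eqref{eq:growth} and interior estimates, a subsequence of $E^i/m_i$ converges on $X\times(0,T]$ to a bounded solution of $\partial_th=-Lh$. It satisfies $\|h_1\|_\infty\leq e^{C_0}$ and $|h_T|(o)\geq\frac12$. This contradicts the choice of $T$ and proves the claim.

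Now let $[0,t_*)$ be the maximal interval on which the flow starting from $g_0$ exists and satisfies $\delta(g_t)<\eta_1$. We apply the claim on successive intervals of length $T$ and use \eqref{eq:growth} on the remaining piece. Together with interpolation, this gives on $[0,t_*)$
\[ \|E_t\|_\infty\leq C\eta\,e^{-ct},\qquad\|\nabla^kE_t\|_\infty\leq C_k\sqrt\eta\,e^{-ct/2}. \]
In a moving orthonormal frame, the time derivatives of $\Rm$ and $\nabla\Rm$ are bounded by $C\sum_{k\leq3}|\nabla^kE|$. Hence $\delta(g_t)\leq C\sqrt\eta$, which is less than $\eta_1/2$ for small $\eta$. So $t_*=\infty$. The remaining assertions follow by integrating \eqref{eq:RF} and its spatial derivatives.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}
\begin{proof}[Proof of Theorem \ref{Thm:main}]
Choose $\lambda''\in(\lambda,\lambda')$. Let $\eta$ be so small that Proposition \ref{Prop:flow} applies and gives both $\delta(g_\infty)\leq\eta_*$ and a bi-Lipschitz constant at most $\min\{2,\lambda'/\lambda''\}$ between $g_0$ and $g_\infty$. Let $C'=C(X,\lambda,\lambda'',\eta)$ be the constant from Proposition \ref{Prop:manifold}, and put $C=2C'$.

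The charts of $Y$ restrict to charts of radius $C'A$. So $Y$ is $(\lambda'',C'A)$-quasi-isometric to a complete manifold $(M,g_0)$ to which Proposition \ref{Prop:flow} applies. By Proposition \ref{Prop:gap}, the limit of the flow satisfies $\delta(g_\infty)=0$. Hence $(M,g_\infty)=\Gamma\backslash X$ with $\Gamma\cong\pi_1(M)$, and $Y$ is $(\lambda',CA)$-quasi-isometric to this manifold. The group $\Gamma$ acts freely on $X$, so it is torsion-free. If $Y$ is simply connected at scale $A$, then $\Gamma$ is trivial by the last assertion of Proposition \ref{Prop:manifold}.
\end{proof}

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{Cor:GH}]
The Gromov--Hausdorff approximations give $(1,A)$-charts of radius $R$ with $A=10\varepsilon R\geq1$. Let $C=C(X,1,\lambda')$ and $\varepsilon=1/(10C)$. Then $R=CA$, and Theorem \ref{Thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:groups}]
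Let $R=CA$ be the radius of the chart, and let $C_2$ be a large constant depending only on $\lambda$. Put $\ell=C_2A$.

Every relation of length at most $R/C_2$ in $\Lambda$ is a consequence of relations of length at most $\ell$. To see this, map the corresponding loop to $X$ by the chart and cone it off along geodesics to the image of the identity. The cone lies in the ball in which the image of the chart is $A$-dense. Since $X$ has nonpositive curvature, the cone can be triangulated with mesh at most $10\lambda A$. Send the vertices back to $\Lambda$ and join neighboring vertices by geodesics. This cuts the loop into loops of length at most $\ell$.

Let $\tilde\Lambda$ be the group with the same generators, defined by all relations of $\Lambda$ of length at most $\ell$. Then $\tilde\Lambda\to\Lambda$ is an isometry between the balls of radius $R/8C_2$ in the Cayley graphs. The Cayley graph of $\tilde\Lambda$ is simply connected at scale $\ell$. By homogeneity it has $(\lambda,\ell)$-charts of radius $R/32C_2$ at all points. If $C$ is large, Theorem \ref{Thm:main} applies with $\ell$ in place of $A$. It shows that $\tilde\Lambda$ is quasi-isometric to $X$.

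By \cite{KL,KL2}, there is a homomorphism $\tilde\Lambda\to\Isom(X)$ with finite kernel whose image $\Gamma$ is a uniform lattice. The image of $\ker(\tilde\Lambda\to\Lambda)$ is normal in $\Gamma$. By Margulis' normal subgroup theorem \cite{Mar} and Borel density, it is trivial or has finite index. In the second case $\Lambda$ is finite. In the first case the homomorphism descends to $\Lambda$, with finite kernel and image $\Gamma$.
\end{proof}

\end{document}
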